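\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\eps}{\varepsilon}

\title{Properly learning DNF formulas at any temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms for learning polynomial-size DNF formulas with membership queries are of two kinds. Fourier methods run in polynomial time, but they do not output a DNF and they need a product distribution or a close relative. Exhaustive search outputs a DNF, but takes time $n^{\Theta(\log n)}$. We determine the complexity of learning with a DNF hypothesis, under the uniform distribution and under Ising models of bounded width at any temperature.

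Our algorithm learns $s$-term DNFs to error $\eps$ in time $\poly(n)\cdot(s/\eps)^{O(\log\log(s/\eps))}$ and outputs $O(s\log(1/\eps))$ terms. Under the randomized exponential time hypothesis, the exponent is optimal at $\eps=1/s$ among learners whose hypotheses have polynomial size. In particular, DNF cannot be properly learned in polynomial time, even with queries and under the uniform distribution.

The algorithm follows from a general theorem on finding the short implicants of an arbitrary Boolean function. Its proof adapts the conditioning trick of Dagan, Daskalakis, Dikkala and Kandiros: we fix all variables outside a sparse random set and apply Fourier analysis to those that remain.
\end{abstract}

\section{Introduction}

A DNF formula is a disjunction of terms, and a term is a conjunction of literals. Learning such formulas has been a central problem since the work of Valiant \cite{Val84}. A learner is \emph{proper} if its hypothesis is again a DNF, so that it can be read as a list of rules.

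We study this problem when the examples come from an \emph{Ising model},
\begin{equation}\label{eq:ising}
\mu(x)\propto\exp\Big(\sum_{e\in E}J_e\chi_e(x)\Big),\qquad x\in\{\pm1\}^n.
\end{equation}
Here $E$ consists of the subsets of $[n]$ of size one or two, and $\chi_e(x)=\prod_{i\in e}x_i$. The \emph{width} of the model is $\max_i\sum_{e\ni i}|J_e|$. We assume only that it is at most a constant $M\ge1$. The interaction graph may be dense and correlations may have long range. The case $J=0$ is the uniform distribution.

\medskip\noindent\framebox{\begin{minipage}{0.97\textwidth}
{\bf Proper DNF Learning with Queries:} Given $s$, $\eps$, independent draws from $\mu$, and query access to an $s$-term DNF $f$, output with probability at least $0.9$ a DNF $h$ such that $\Pr_\mu[h\ne f]\le\eps$.
\end{minipage}}\medskip

For worst-case distributions this task is NP-hard \cite{Fel09}. For the uniform distribution, Jackson \cite{Jac97} gave a polynomial-time algorithm that is not proper. To our knowledge, the fastest proper learner has remained the $n^{O(\log(s/\eps))}$ search of Verbeurgt \cite{Ver90}, and no lower bound has excluded polynomial time. For general Ising models we know of nothing faster than that search, even with improper hypotheses.

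We show that the answer lies strictly between polynomial time and exhaustive search, and that up to a constant in the exponent it does not depend on the temperature. Table~\ref{tbl} summarizes the results.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}\hline
 & \bf Distribution & \bf Hypothesis & \bf Time\\\hline
\cite{Ver90} & uniform & DNF & $n^{O(\log s)}$\\
\cite{Jac97} & product & not a DNF & $\poly(s)$\\
\cite{HK25} & certain tree networks & not a DNF & $\poly(s)$\\\hline
Corollary~\ref{cor:dnf} & every Ising model & $O(s\log s)$-term DNF & $s^{O(\log\log s)}$\\
Theorem~\ref{thm:lb} & every samplable Ising model & $\poly(s)$-term DNF & $s^{\Omega(\log\log s)}$\\\hline
\end{tabular}
\caption{Learning $s$-term DNFs to error $1/s$, omitting $\poly(n)$ factors. Ising models have bounded width. The last row assumes the randomized exponential time hypothesis.}\label{tbl}
\end{table}

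\section{Our Results}

\subsection{A general upper bound}

We identify a term $\sigma$ with the partial assignment that satisfies it. Its \emph{width} is its number of literals, and a \emph{subterm} is obtained by deleting literals. We write $x^\sigma$ for $x$ overwritten by $\sigma$.

\begin{definition}
Let $f:\{\pm1\}^n\to\{0,1\}$, and put $\err(\sigma)=\Pr_{x\sim\mu}[f(x^\sigma)=0]$. The term $\sigma$ is a \emph{$\delta$-implicant} of $f$ if $\err(\sigma)\le\delta$, and an \emph{implicant} if $\err(\sigma)=0$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\mu$ be an unknown Ising model of width at most $M$, and let $f:\{\pm1\}^n\to\{0,1\}$ be arbitrary. There is an algorithm that, given $M$, $k\ge1$, $\delta\in(0,1/2]$, draws from $\mu$ and queries to $f$, runs in time
\[
\poly(n,1/\delta)\cdot\big(e^Mk\log(2/\delta)\big)^{O(k)}
\]
and outputs a list of terms. With probability at least $0.95$, every implicant of $f$ of width at most $k$ has a subterm in the list that is a $\delta$-implicant.
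\end{theorem}

\begin{remark}[Tightness of the bound]
Let $\mu$ be uniform, let $f$ be the AND of $k$ ORs on disjoint sets of $k$ variables, and let $\delta=2^{-k-1}$. Choosing one variable from each OR gives an implicant, and none of its proper subterms is a $\delta$-implicant. The list must therefore contain $k^k$ terms.
\end{remark}

\subsection{Applications of the upper bound}

In the two statements below, $s\ge8$, $\eps\le1/2$, and $C(M)=e^{O(M)}$.

\begin{corollary}\label{cor:dnf}
Under every Ising model of width at most $M$, known or not, $s$-term DNFs can be properly learned with queries in time
\[
\poly(n)\cdot(s/\eps)^{C(M)\log\log(s/\eps)}.
\]
The hypothesis has $O(s\log(1/\eps))$ terms.
\end{corollary}

Since Theorem~\ref{thm:main} assumes nothing about $f$, it also gives a proper learner in the reliable agnostic model of \cite{KKM12}.

\begin{corollary}\label{cor:rel}
Let $f$ be arbitrary, and let $\mathrm{opt}$ be the least value of $\Pr_\mu[f^*\ne f]$ over DNFs $f^*\le f$ with at most $s$ terms. In the same time one can find, with probability at least $0.9$, a DNF $h$ with $O(s\log(1/\eps))$ terms such that
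\[
\Pr_\mu[h=1,\,f=0]\le\eps/2,\qquad \Pr_\mu[h=0,\,f=1]\le\mathrm{opt}+\eps/2.
\]
\end{corollary}

\subsection{Lower bounds}

The \emph{randomized exponential time hypothesis} (ETH) \cite{IP01,DHM14} states that, for some $c_0>0$, no bounded-error randomized algorithm decides 3-SAT on $N$ variables in time $2^{c_0N}$. Call a sequence $(\mu_n)$ of Ising models \emph{samplable} if its parameters and its samples can be generated in time $\poly(n)$. The uniform distributions are an example.

\begin{theorem}\label{thm:lb}
Assume randomized ETH. For all $M,A\ge1$ there is $c>0$ such that the following holds for every samplable sequence $(\mu_n)$ of width at most $M$. No algorithm learns $s$-term DNFs with queries under $\mu_n$, to error $1/s$ and by DNFs with at most $s^A$ terms, in time $\poly(n)\cdot s^{c\log\log s}$. This is so even if $n\le s$ and the learner is told $\mu_n$.
\end{theorem}

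When $n\le s$ and $\eps=1/s$, a learner with running time $(ns/\eps)^a$ outputs at most $s^{3a}$ terms. This gives:

\begin{corollary}\label{cor:nopoly}
Assume randomized ETH. No $\poly(n,s,1/\eps)$-time algorithm properly learns DNF with queries under the uniform distribution, whatever the size of its hypothesis.
\end{corollary}

We do not determine the optimal exponent for constant $\eps$ or for hypotheses of superpolynomial size. We also leave open whether an improper learner can run in polynomial time at low temperature.

\section{Overview of Techniques}

\subsection{Key Technical Insights}

\paragraph{From an Ising model to uniform subcubes.}
Dagan, Daskalakis, Dikkala and Kandiros \cite{DDDK21} estimate Ising models from one sample by means of a \emph{conditioning trick}. They sample a sparse random set of vertices and discard those that interact too strongly with the rest of the set. Each vertex survives with constant probability, and given the other spins the survivors form a high-temperature model. Estimates proved in these conditional models are then averaged.

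We follow this scheme with one change. Fourier analysis needs exact independence, so we let the discarding rule depend on the spins, through the coupling of Swendsen--Wang and Edwards--Sokal \cite{SW87,ES88}. The survivors are then exactly uniform given the other spins.

\paragraph{Comparing coefficients with the mean.}
A function with values in $\{0,1\}$ and small mean $\beta$ can have many Fourier coefficients that are large in absolute terms. However, only about $\tau^{-2}\log^j(1/\beta)$ coefficients of degree $j$ can exceed $\tau\beta$. Measuring coefficients relative to the mean is what keeps $1/\delta$ out of the base of the exponential in Theorem~\ref{thm:main}.

\subsection{Proof Sketch of our Upper Bound}

Suppose first that $\mu$ is uniform. Let $\sigma$ be a subterm of an implicant $T$, and let $g(x)=1-f(x^\sigma)$ have mean above $\delta$. The function $g$ vanishes on a subcube of codimension at most $k$. So some nonempty set $S$ of the missing variables has $|\hat g(S)|\ge(2k)^{-|S|}\E g$. Only $(k\log(2/\delta))^{O(j)}$ sets of size $j$ are this heavy, and they can be found with queries. We guess one and add it to $\sigma$. Each new literal costs a factor $\poly(k,\log(1/\delta))$, and there are at most $k$ literals.

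For an Ising model we look for $S$ on a random subcube supplied by the conditioning trick. The main point, Lemma~\ref{lem:heavy}, is that some \emph{superset} of $S$ is heavy there. The extra variables are neighbors of $S$. Because the free set is sparse, there are only $O(|S|)$ of them, so the cost per literal is still polynomial.

\subsection{Proof Sketch of our Lower Bound}

The lower bound uses different tools. We first encode a formula on $N$ variables as a hitting set problem whose solutions have size $K=\Theta(N/\log N)$. We then define a function that is zero only when one of the sets displays a prescribed pattern. Any good DNF for it contains a short term that yields a hitting set.

The difficulty is that a query learner inspects the function everywhere. It must therefore be \emph{exactly} a small DNF when a hitting set exists, although we cannot use that set to define it. We arrange this with a variant of the cheat sheets of \cite{ABK16}. Reading the hitting set leaves few possible patterns. Each pattern comes with a short certificate for an address, and the address says which small part of the input remains to be read.

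\section{Comparison to Prior work}

\paragraph{Comparison with upper bounds.}
The closest proper learner is that of Blanc, Lange, Qiao and Tan \cite{BLQT22}. It learns decision trees under the uniform distribution in time $\poly(n)(s/\eps)^{O(\log(\log(s)/\eps))}$ by branching on influential variables. We share the idea of branching over few candidates. We branch on sets of variables, handle all DNFs, and keep the exponent $O(\log\log s)$ when $\eps=1/s$. Mansour's $n^{O(\log\log n)}$ algorithm for DNF \cite{Man95} is improper. Alman, Nadimpalli, Patel and Servedio \cite{ANPS25} list-decode one term of a DNF under any distribution in quasi-polynomial time, and properly learn DNFs whose terms all have the same width.

Beyond product measures, \cite{AFK13} learn decision trees of logarithmic depth under locally smooth distributions, and \cite{HK25} extend Fourier algorithms for DNF to certain Bayesian networks. The papers \cite{CGMV26,FYYZ26} learn constant-depth circuits from random examples in quasi-polynomial time under high-temperature graphical models.

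\paragraph{Comparison with lower bounds.}
The hardness results of \cite{ABFKP08,KST23} and the main learning result of \cite{Fel09} use specially built distributions. For the uniform distribution with queries, \cite{Fel09} proves hardness when the hypothesis must be nearly as small as the target. Theorem~\ref{thm:lb} allows any polynomial size and matches the upper bound. Its hard targets are decision trees, and it applies to every hypothesis that can be rewritten efficiently as a DNF of polynomial size.

\section{Further Notation and Definitions}

We write $\var(\sigma)$ for the variables of a term and $x_{-S}$ for the coordinates outside $S$. Elements of $E$ are called \emph{edges}. For $S\subseteq[n]$ put
\[
H_S(x)=\sum_{e\cap S\neq\emptyset}J_e\chi_e(x),\qquad W(S)=\sum_{e\cap S\ne\emptyset}|J_e|\le M|S|.
\]
Let $\kappa=2e^{2M}$. Flipping one coordinate changes $\mu(x)$ by a factor of at most $e^{2M}$. Hence a literal has probability at most $(1+e^{-2M})^{-1}\le e^{-1/\kappa}$ given all other coordinates, and
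\begin{equation}\label{eq:long}
\text{a term of width $w$ is satisfied with probability at most } e^{-w/\kappa}.
\end{equation}

A \emph{restriction} $\rho=(I,x_{-I})$ fixes the coordinates outside $I$. The restricted function is $g_\rho:\{\pm1\}^I\to\{0,1\}$. Its Fourier coefficients $\hat g_\rho(U)$, $U\subseteq I$, are taken with respect to the uniform measure. We use two standard facts about a function $g:\{\pm1\}^m\to\{0,1\}$; see \cite[Chapters 3 and 9]{OD14}.

\begin{itemize}
\item \emph{Hypercontractivity.} For $u\in[0,1]$, we have $\sum_Uu^{|U|}\hat g(U)^2\le\|g\|_{1+u}^2=\hat g(\emptyset)^{2/(1+u)}$.
\item \emph{The KM algorithm} \cite{GL89,KM93}. Given queries to $g$ and $\theta>0$, it runs in time $\poly(m,1/\theta)$. With probability at least $1/2$ it lists $\emptyset$ and all $U$ with $|\hat g(U)|\ge\theta$, and gives for every listed $U$ an estimate $c_U$ with $|c_U-\hat g(U)|\le\theta/4$.
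\end{itemize}

\section{Analyzing the Search Procedure}

\subsection{Overview of the proof}

We assume here that $J$ is known, and remove this assumption in Section~\ref{sec:trick}. Set
\[
\eta=\frac1{\kappa k}\le\frac1{14},\qquad \tau_j=\frac{\eta^{2j}}4,\qquad \Lambda=\ln\frac1{\tau_k\delta}\ge1.
\]
Given $x$, the \emph{free set} $I$ is drawn as follows. Declare each edge $e$ \emph{open} independently with probability $1-\exp(-|J_e|-J_e\chi_e(x))$. Independently, \emph{mark} each vertex with probability $\eta$. Let $I$ consist of the marked vertices that lie in no open edge, and let $\rho=(I,x_{-I})$.

\begin{lemma}[Conditioning trick]\label{lem:trick}
If $x\sim\mu$, then $x_I$ is uniform given $\rho$. Moreover, for every $S\subseteq[n]$,
\[
\Pr[S\subseteq I\mid x]=\eta^{|S|}\exp\big(-W(S)-H_S(x)\big).
\]
\end{lemma}

The proof is in Section~\ref{sec:trick}. The next lemma says that a term on which $g$ vanishes leaves a trace on the random subcube.

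\begin{lemma}\label{lem:heavy}
Let $g:\{\pm1\}^n\to\{0,1\}$ have mean $\alpha=\E_\mu g>0$. Suppose that $g(x^T)=0$ for all $x$, where $T$ has width at most $k$. Then there is a nonempty $S\subseteq\var(T)$, of size $j$ say, with the following property. Draw $x\sim\mu(\cdot\mid g=1)$ and then its free set $I$. With probability at least $\tau_j$, we have $\hat g_\rho(\emptyset)\ge\tau_j\alpha$ and there is a set $U$ such that
\[
S\subseteq U\subseteq I,\qquad|U|\le4j,\qquad|\hat g_\rho(U)|\ge\tau_j\,\hat g_\rho(\emptyset).
\]
\end{lemma}

The algorithm repeatedly calls the following procedure.

\medskip\noindent{\bf Procedure} $\textsc{Grow}(\sigma)$. Let $g(x)=1-f(x^\sigma)$.
\begin{enumerate}
\item Choose $j\in[k]$ uniformly and put $\tau=\tau_j$.
\item Take $\lceil1/\delta\rceil$ draws from $\mu$, and let $x$ be the first with $g(x)=1$. Draw its free set $I$.
\item Run KM on $g_\rho$ with $\theta=\tau^2\delta$. Keep the listed sets $U$ with $|U|\le4j$ and $|c_U|\ge\tau c_\emptyset/2$.
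\item Choose a kept set $U$ uniformly, a subset $S\subseteq U\setminus\var(\sigma)$ uniformly, and uniform signs on $S$. Return $\sigma$ extended by these literals.
\end{enumerate}
If there is no such $x$ or no kept set, the procedure returns $\sigma$.

\begin{lemma}\label{lem:step}
Let $p=(\eta/\Lambda)^{14}$. Let $T$ be an implicant of $f$ of width at most $k$, and let $\sigma$ be a subterm of $T$ with $\err(\sigma)>\delta$. Then for some $j\ge1$, with probability at least $p^j$, $\textsc{Grow}(\sigma)$ returns a subterm of $T$ with $j$ more literals.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:heavy}}

\paragraph{Choosing $S$.}
For $S\subseteq\var(T)$ let $T_S$ be the corresponding subterm, and define
\[
a(S)=\E_\mu\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,g(x^{T_{S'}}).
\]
Then $a(\emptyset)=\alpha$. By M\"obius inversion, $\sum_{S\subseteq\var(T)}a(S)=\E_\mu g(x^T)=0$. Since
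\[
\sum_{\emptyset\ne S\subseteq\var(T)}(2k)^{-|S|}\le e^{1/2}-1<1,
\]
some nonempty $S$ has $|a(S)|\ge(2k)^{-j}\alpha$, where $j=|S|$. Fix this $S$ and write $\tau=\tau_j$.

\paragraph{Passing to the subcube.}
If $x$ agrees with $T$ at some $i\in S$, the sum defining $a(S)$ cancels in pairs. Otherwise $x_S=-T_S$, and the sum equals $\chi_S(T)\sum_{z\in\{\pm1\}^S}\chi_S(z)g(z,x_{-S})$. Therefore
\begin{align}
|a(S)|&=\Big|\sum_x\mu(-T_S,x_{-S})\,\chi_S(x)g(x)\Big|
=\Big|\E_\mu\big[\chi_S(x)g(x)\,e^{H_S(-T_S,x_{-S})-H_S(x)}\big]\Big|\notag\\
&=\eta^{-j}e^{W(S)}\,\Big|\E\big[\one(S\subseteq I)\,\chi_S(x)g(x)\,e^{H_S(-T_S,x_{-S})}\big]\Big|,\label{eq:a}
\end{align}
where the last step uses Lemma~\ref{lem:trick}.

We next expand the remaining exponential. For real $b$ and $y\in\{\pm1\}$,
\[
e^{by}=e^{|b|}\big(1-p_b+p_b\,\mathrm{sgn}(b)\,y\big),\qquad p_b=\tfrac12(1-e^{-2|b|})\le|b|.
\]
Select each edge $e$ that meets $S$ with probability $p_{J_e}$, independently of everything else. Let $Y$ be the set of vertices outside $S$ that lie in an odd number of selected edges. Multiplying the identity over the edges gives
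\[
e^{H_S(-T_S,x_{-S})}=e^{W(S)}\,\E\big[\zeta\,\chi_Y(x)\big],
\]
where the expectation is over the selection and the sign $\zeta$ depends only on the selection. An edge meeting $S$ has at most one vertex outside $S$. So the events $\{l\in Y\}$ are independent, and their probabilities sum to at most $Mj$.

Substitute this into \eqref{eq:a} and condition on the selection and on $\rho$. As $x_I$ is uniform, on the event $S\subseteq I$ the conditional mean of $g\chi_S\chi_Y$ is $\pm\hat g_\rho(U)$, where $U=S\cup(Y\cap I)$. Hence
\begin{equation}\label{eq:mean}
\E\big[\one(S\subseteq I)\,|\hat g_\rho(U)|\big]\ge\Big(\frac{\eta}{2ke^{2M}}\Big)^j\alpha=\eta^{2j}\alpha=4\tau\alpha.
\end{equation}

\paragraph{From the mean to a likely event.}
Let $\nu$ be the joint law of all these variables conditioned on $g(x)=1$. This is the experiment in the statement. The law of $\rho$ under $\nu$ has density $\hat g_\rho(\emptyset)/\alpha$ with respect to its original law. Define
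\[
Z=\one(S\subseteq I)\,|\hat g_\rho(U)|\big/\hat g_\rho(\emptyset).
\]
We have $Z\in[0,1]$ because $g\ge0$, and $\E_\nu Z\ge4\tau$ by \eqref{eq:mean}. Thus $\nu(Z\ge\tau)\ge3\tau$.

Two events must be excluded. First, the formula for the density gives $\nu(\hat g_\rho(\emptyset)<\tau\alpha)\le\tau$. Second, the marks remain independent of each other and of $Y$ under $\nu$, and every vertex of $I$ is marked. Therefore
\[
\nu(|Y\cap I|\ge3j)\le\frac{(\eta Mj)^{3j}}{(3j)!}\le(\eta M)^{3j}=\eta^{2j}(\eta M^3)^j\le\tau,
\]
since $\eta M^3\le M^3e^{-2M}/2<1/4$. An event of probability at least $\tau$ remains, and on it all the conclusions hold. \qed

\subsection{Proof of Lemma~\ref{lem:step} and Theorem~\ref{thm:main}}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
The function $g$ has mean $\alpha=\err(\sigma)>\delta$. It vanishes on the term formed by the literals of $T$ that are missing from $\sigma$. Apply Lemma~\ref{lem:heavy} to this term to obtain $S$ and $j$.

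Step 1 chooses this $j$ with probability $1/k$. Step 2 finds an $x$ with probability at least $1/2$, and $x$ then has law $\mu(\cdot\mid g=1)$. The event of Lemma~\ref{lem:heavy} has probability at least $\tau$, and KM succeeds with probability at least $1/2$. Assume that all of this happens.

Write $\beta=\hat g_\rho(\emptyset)\ge\tau\delta$. Then $\theta\le\tau\beta$, so $c_\emptyset\in[3\beta/4,5\beta/4]$. The set $U$ from Lemma~\ref{lem:heavy} is listed, and it is kept because $|c_U|\ge3\tau\beta/4\ge\tau c_\emptyset/2$. Conversely, every kept set has a coefficient of absolute value at least $3\tau\beta/8-\tau\beta/4=\tau\beta/8$. Hypercontractivity and $\beta\ge e^{-\Lambda}$ give
\[
\sum_{U'}\Lambda^{-|U'|}\hat g_\rho(U')^2\le\beta^{2-2/\Lambda}\le e^2\beta^2.
\]
So at most $64e^2\Lambda^{4j}\tau^{-2}$ sets are kept. If Step 4 chooses $U$, it chooses $S$ and the signs of $T$ with probability at least $2^{-5j}$. The overall probability is at least
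\[
\frac{\tau^3}{4k\cdot64e^2\Lambda^{4j}2^{5j}}\ge\frac{\eta^{8j+6}}{\Lambda^{4j}}\ge p^j,
\]
where we used $\tau^3=\eta^{6j}/64$, $1/k\ge\eta$ and $\eta\le1/14$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for known $J$]
A \emph{run} starts from the empty term, applies \textsc{Grow} $k$ times, and adds all $k+1$ terms to the list. Fix an implicant $T$ of width at most $k$. Suppose that the current term is a subterm of $T$ with $u$ literals missing. We claim that with probability at least $p^u$ we reach, within $u$ more calls, a subterm of $T$ that is a $\delta$-implicant. This is trivial if the current term is a $\delta$-implicant, which includes the case $u=0$. Otherwise it follows from Lemma~\ref{lem:step} by induction on $u$.

So one run succeeds for $T$ with probability at least $p^k$. There are at most $(2n+1)^k$ choices of $T$. After $\lceil p^{-k}\ln(100(2n+1)^k)\rceil$ independent runs, all of them are covered with probability at least $0.99$. Finally, $1/p=(e^Mk\log(2/\delta))^{O(1)}$, and each call takes time $\poly(n,1/\delta,\eta^{-k})$.
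\end{proof}

\section{Applications}

Corollary~\ref{cor:dnf} is the case $\mathrm{opt}=0$ of Corollary~\ref{cor:rel}. We derive the latter by the usual greedy covering argument.

\begin{proof}[Proof of Corollary~\ref{cor:rel}]
Apply Theorem~\ref{thm:main} with
\[
k=\lceil\kappa\ln(8s/\eps)\rceil,\qquad R=\lceil s\ln(8/\eps)\rceil,\qquad\delta=\eps/(8R),
\]
and let $\mathcal L$ be the resulting list. Draw $O(R\log(2|\mathcal L|)/\delta^2)$ new examples and query their labels. With probability $0.99$, for every OR $h$ of at most $R$ listed terms, the empirical frequencies of $\{h=1,f=0\}$ and $\{h=1,f=1\}$ are accurate to within $\delta$.

Discard every term whose empirical frequency of false positives exceeds $2\delta$. Then, for $R$ rounds, add to $h$ the remaining term that covers the most uncovered positive examples. (If no term remains, output $h=0$.) The false positives of $h$ have probability at most $3R\delta\le\eps/2$.

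Let $f^*$ attain $\mathrm{opt}$. Its terms are implicants of $f$. By \eqref{eq:long}, those of width above $k$ have total probability at most $\eps/8$. Each of the others has a listed subterm $\sigma$ with $\err(\sigma)\le\delta$. If $x$ satisfies $\sigma$ then $x^\sigma=x$, so the false positives of $\sigma$ have probability at most $\delta$, and $\sigma$ is not discarded. Hence at most $s$ remaining terms cover positives of probability at least $\Pr[f^*=1]-\eps/8$.

Each greedy round closes a $1/s$ fraction of the empirical gap to this cover, so the final gap is at most $e^{-R/s}\le\eps/8$. Thus
\[
\Pr[h=1,f=1]\ge\Pr[f^*=1]-\eps/4-2\delta\ge\Pr[f=1]-\mathrm{opt}-\eps/2.
\]
The running time follows from $k=O(e^{2M}\log(s/\eps))$ and $1/\delta=\poly(s/\eps)$.
\end{proof}

\section{The Conditioning Trick}\label{sec:trick}

\begin{proof}[Proof of Lemma~\ref{lem:trick}]
Let $O$ be the set of open edges. The probability of the pair $(x,O)$ is proportional to
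\[
\prod_{e\notin O}e^{-|J_e|}\prod_{e\in O}\big(e^{J_e\chi_e(x)}-e^{-|J_e|}\big).
\]
This does not depend on the spins that lie in no open edge. The marks are independent of $(x,O)$. So $x_I$ is uniform given $O$, the marks and $x_{-I}$, and hence also given $\rho$. For the second claim, $S\subseteq I$ holds exactly when every vertex of $S$ is marked and no edge meeting $S$ is open. These events are independent given $x$.
\end{proof}

\paragraph{Unknown parameters.}
The algorithm uses $J$ only to open edges. Klivans and Meka \cite{KM17} estimate all pair coefficients of an Ising model of width at most $M$ to additive error $\xi$, with probability $0.99$, in time $\poly(n,e^M,1/\xi)$. The external fields then follow from the identity
\[
e^{2J_{\{i\}}}=\frac{\E[\one(x_i=1)e^{-m_i(x)}]}{\E[\one(x_i=-1)e^{m_i(x)}]},\qquad m_i(x)=\sum_{l\ne i}J_{\{i,l\}}x_l.
\]
Both expectations lie between $e^{-O(M)}$ and $e^M$. Sampling therefore gives every $J_e$ to error $\xi$ in time $\poly(n,e^M,1/\xi)$, with probability $0.98$.

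The probability of opening $e$ is $2$-Lipschitz in $J_e$. Suppose the algorithm draws at most $t$ free sets, and take $\xi=1/(200n^2t)$. Its executions with the true and the estimated parameters can then be coupled to agree with probability $0.99$. The running time grows only polynomially, which completes the proof of Theorem~\ref{thm:main}.

\section{The Lower Bound}

Throughout this section, $N$ is large and asymptotic notation hides constants that depend on $M$ and $A$. We start from a hitting set problem, constructed in Appendix~\ref{app}.

\begin{lemma}\label{lem:hit}
For every integer $G\ge1$ there is an integer $C$ with the following property. Given a 3-CNF $\varphi$ on $N$ variables, one can compute in time $2^{o(N)}$:
\begin{itemize}
\item integers $K=\Theta(N/\log N)$ and $r\ge K^{0.8}$, and a set $\Omega$ of size $\poly(N)$;
\item \emph{windows} $Q_1,\dots,Q_P\subseteq\Omega$ of size at most $K$, where $2\le P\le\poly(N)$;
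\item families $\B_i$ of subsets of $Q_i$, with $\sum_i|\B_i|\le2^{Cr}$.
\end{itemize}
They satisfy:
\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, some $V\subseteq\Omega$ of size $K$ has $|V\cap B|\ge r$ for all $i$ and all $B\in\B_i$.
\item[(b)] If $\varphi$ is unsatisfiable, every $U\subseteq\Omega$ of size at most $GK$ is disjoint from some $B\in\bigcup_i\B_i$.
\end{enumerate}
\end{lemma}

Put $c_1=\lceil40M\rceil$ and $G=\lceil\kappa Ac_1\rceil$. Apply the lemma, and then set
\[
\lambda=C+2,\qquad s=2^{c_1\lambda K},\qquad w=\kappa Ac_1\lambda K.
\]

\subsection{The target function}

The input bits are divided into \emph{cells} and \emph{switches}.

\paragraph{Cells.}
Each element of $\Omega$ is a cell of $8\lambda$ bits, viewed as a vector over $\F_2$. The \emph{value} of a cell is its image under a fixed $\lambda\times8\lambda$ matrix in which every nontrivial combination of rows has weight above $\lambda$. A random matrix fails to have this property with probability at most $2^\lambda2^{4.4\lambda}2^{-8\lambda}<1$, so such a matrix exists. Deleting any $\lambda$ columns leaves it of full rank. Consequently, \emph{a cell in which at most $\lambda$ bits are fixed can still take every value}. This is the linear resilient function of \cite{CGH85}.

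\paragraph{Switches.}
Let $d=\lceil\log_2P\rceil$, and let $b$ be the least integer with $b^3>w$. There are $d$ arrays of switches. Each array has $b^2$ rows, and each row has $b^2$ \emph{long} switches and $b$ \emph{short} switches. Let $n_0=d(b^4+b^3)$ be the total number. A switch is a block of $\lceil\kappa\ln(10n_0)\rceil=O(\log K)$ bits, and it is \emph{on} if all its bits are $+1$. By \eqref{eq:long}, all switches are off with probability at least $0.9$.

An array has certificates of two types.
\begin{itemize}
\item A \emph{$1$-certificate} says that in a specified row, a specified short switch is on and all long switches are off.
\item A \emph{$0$-certificate} specifies at most $b$ rows and says that all their short switches are off. In every other row it says that a specified long switch is on.
\end{itemize}
Each certificate involves at most $2b^2$ switches and requires some switch to be on. Certificates of opposite types contradict each other. This gadget is modeled on the partial functions of Balodis, Ben-David, G\"o\"os, Jain and Kothari \cite{BBG21}.

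Give the windows distinct addresses in $\{0,1\}^d$. A \emph{certificate for $i$} consists of one certificate in each array, whose types spell the address of $Q_i$. Certificates for different windows cannot hold together. Each involves $O(K^{2/3}\log^2K)$ bits, and there are $2^{O(K^{2/3}\log^2K)}\le2^r$ of them in total.

\begin{lemma}\label{lem:switch}
Suppose that all switches are off and at most $w$ of them are frozen. For every $i$, some certificate for $i$ can be made true by turning on at most $db^2$ switches that are not frozen.
\end{lemma}
\begin{proof}
Consider one array. It has $b^3>w$ short switches, and turning on an unfrozen one satisfies a $1$-certificate. Fewer than $b$ rows have all their $b^2$ long switches frozen. Turning on an unfrozen long switch in every other row satisfies a $0$-certificate.
\end{proof}

\paragraph{Definition of $f$.}
A \emph{triple} $(i,B,c)$ consists of a window index $i$, a set $B\in\B_i$, and a certificate $c$ for $i$. There are at most $2^{(C+1)r}$ triples. Give each one an independent uniformly random \emph{pattern}, which assigns a value to every cell of $B$. The triple \emph{fires} on $x$ if $c$ holds and the cells of $B$ have the values in the pattern. Define
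\[
f(x)=0\quad\Longleftrightarrow\quad\text{some triple fires on }x.
\]
The number of variables is $n=\poly(N)\le s$. The patterns can be generated, and $f$ can be evaluated, in time $2^{o(N)}$.

\subsection{Satisfiable formulas give small DNFs}

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then with probability $1-o(1)$ over the patterns, $f$ is a DNF with at most $s$ terms.
\end{lemma}
\begin{proof}
Take $V$ as in Lemma~\ref{lem:hit}(a). Given values $z$ for the cells of $V$, call a triple a \emph{candidate} if its pattern agrees with $z$ on $V\cap B$. For fixed $z$, the triples are candidates independently, each with probability at most $2^{-\lambda r}$. Let $j=\lceil2\lambda K/r\rceil$. The probability that some $z$ has at least $j$ candidates is at most
\[
2^{\lambda K}\big(2^{(C+1)r}2^{-\lambda r}\big)^j=2^{\lambda K-rj}\le2^{-\lambda K}.
\]
Assume that no $z$ does. The following decision tree computes $f$ on every input.

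First read the cells of $V$, which takes $8\lambda K$ queries. Only candidates can fire. Next read the switches in the certificates of all candidates, which takes $O(jK^{2/3}\log^2K)=o(K)$ queries. If none of these certificates holds, output $1$. Otherwise those that hold are all for the same window $Q_i$. Read the cells of $Q_i$, using at most $8\lambda K$ queries. This determines which candidates fire.

The depth is at most $17\lambda K\le\log_2s$. The leaves labeled $1$ form the required DNF.
\end{proof}

\subsection{Unsatisfiable formulas have no small approximation}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable, then for every choice of patterns, every DNF $h$ with at most $s^A$ terms has $\Pr_{\mu_n}[h\ne f]\ge3/s$.
\end{lemma}
\begin{proof}
Suppose not. By \eqref{eq:long}, the terms of $h$ of width above $w$ have total probability at most $s^Ae^{-w/\kappa}=o(1)$. When all switches are off, $f=1$. Let $X$ be the set of inputs that have all switches off and satisfy a term of $h$ of width at most $w$. Then $\mu_n(X)\ge0.9-o(1)\ge1/2$.

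Take $x\in X$ and such a term $\sigma$. Let $U$ be the set of cells in which $\sigma$ fixes more than $\lambda$ bits. Then $|U|\le w/\lambda\le GK$, so Lemma~\ref{lem:hit}(b) gives $i$ and $B\in\B_i$ with $B\cap U=\emptyset$.

Freeze the switches that meet $\var(\sigma)$. By Lemma~\ref{lem:switch}, we can turn on other switches so that a certificate $c$ for $i$ holds. Each cell of $B$ has at most $\lambda$ bits in $\var(\sigma)$. By changing its other bits, we can give it the value in the pattern of $(i,B,c)$. The resulting input $x'$ still satisfies $\sigma$, and this triple fires on it. So $h(x')=1$ and $f(x')=0$.

The inputs $x$ and $x'$ differ in at most $8\lambda K+o(K)\le9\lambda K$ bits, so $\mu_n(x')\ge e^{-18M\lambda K}\mu_n(x)$. One can recover $x$ from $x'$, the index $i$, and the old contents of $Q_i$ and of the changed switches. The changed switches are those that are on in $x'$. Hence each $x'$ has at most $P\cdot2^{8\lambda K+o(K)}\le2^{9\lambda K}$ preimages. It follows that
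\[
\Pr[h\ne f]\ge\tfrac12\,2^{-9\lambda K}e^{-18M\lambda K}\ge\tfrac12\,2^{-35M\lambda K}\ge3/s,
\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Suppose that a learner as in the theorem exists. Given $\varphi$, construct $f$ and run the learner up to its time bound. Answer its queries by evaluating $f$, and generate its examples from $\mu_n$. Reject unless it returns a DNF $h$ with at most $s^A$ terms. Otherwise estimate the error of $h$ from $O(s^2)$ new examples, and accept if the estimate is below $2/s$.

By Lemmas~\ref{lem:yes} and~\ref{lem:no}, this decides whether $\varphi$ is satisfiable with probability at least $2/3$. Since $\log s=\Theta(N/\log N)$, we have $s^{O(1)}=2^{o(N)}$ and $\log s\cdot\log\log s\le C'N$, where $C'$ depends only on $M$ and $A$. The total time is $2^{cC'N+o(N)}$. For $c<c_0/C'$ this contradicts randomized ETH. \qed

\appendix
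\section{Proof of Lemma~\ref{lem:hit}}\label{app}

\subsection{Short lists of local assignments}

We need a simple variant of the ``baby PCP'' theorem of Barto and Kozik \cite{BK22}. A clause is \emph{inside} a set $S$ of variables if all its variables belong to $S$. We assume that $\varphi$ has no empty clause. Let $D_0=0$ and $D_\ell=3(D_{\ell-1}+1)$.

\begin{lemma}\label{lem:baby}
Suppose that for every $S$ with $|S|\le D_\ell$ we have a nonempty set $\mathcal A(S)$ of at most $\ell$ assignments to $S$. Suppose that they satisfy the clauses inside $S$, and that their restrictions to each $S'\subseteq S$ lie in $\mathcal A(S')$. Then $\varphi$ is satisfiable.
\end{lemma}
\begin{proof}
We use induction on $\ell$. For $\ell=0$ the hypothesis cannot hold. For $\ell\ge1$, call a variable $v$ \emph{decided} if there is a set $S_v$ of size at most $D_{\ell-1}$ such that all members of $\mathcal A(S_v\cup\{v\})$ give $v$ the same value $a_v$.

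Suppose that every variable is decided. Given a clause, let $S$ be the union of the sets $S_v\cup\{v\}$ over its variables, so that $|S|\le D_\ell$. Any member of $\mathcal A(S)$ satisfies the clause and agrees with $a$ on its variables. Thus $a$ satisfies $\varphi$.

Otherwise fix an undecided $v$. For $|S|\le D_{\ell-1}$, let $\mathcal A'(S)$ consist of the restrictions to $S$ of the members of $\mathcal A(S\cup\{v\})$ in which $v$ is false. Both values of $v$ occur in $\mathcal A(S\cup\{v\})$, so $1\le|\mathcal A'(S)|\le\ell-1$. The other two conditions are inherited, and the induction hypothesis applies.
\end{proof}

\subsection{The construction}

We encode assignments by a concatenated Reed--Muller code, and decode along curves as in \cite{STV01}. Set $D=D_{8G}$ and $\xi=1/(64G^2)$, and let $\Gamma$ be an alphabet of size $2^{4/\xi}$. These are constants. Let $q=\Theta(N^{0.1})$ be a power of two, and put
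\[
m=\lfloor\log_{|\Gamma|}(q/2^D)\rfloor=\Theta(\log N),\qquad t=\lfloor\xi q/(8D)\rfloor.
\]

\paragraph{Encoding.}
After padding, split the variables into $m$ \emph{lanes}. Split each lane into $t^2$ pieces of $L$ bits, where $L=\Theta(N/(mt^2))$ is a multiple of $\log_2q$. Index the pieces by the points of a $t\times t$ grid in $\F_q^2$.

For an assignment $a$ and a lane $e$, let $p^a_e:\F_q^2\to\F_q^{L/\log_2q}$ be the polynomial map, of degree less than $t$ in each variable, that takes each grid point to the corresponding piece of $a$. It depends $\F_2$-linearly on $a$.

Fix a code $\mathrm{Enc}:\{0,1\}^L\to\Gamma^L$ in which distinct codewords agree in at most $\xi L/2$ places. A given word agrees in more places with at most $2^L|\Gamma|^{L-\xi L/2}=2^{-L}|\Gamma|^L$ words. So a greedy search finds such a code in time $2^{O(L)}$.

A \emph{position} is a pair $(v,z)\in\F_q^2\times[L]$. The \emph{label} of $a$ at this position is
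\[
\big(\mathrm{Enc}(p^a_e(v))_z\big)_{e\in[m]}\in\Gamma^m.
\]
Let $\Omega$ be the set of all pairs of a position and an element of $\Gamma^m$. Let $V(a)\subseteq\Omega$ pair each position with the label of $a$. Its size is $K=q^2L=\Theta(N/\log N)$. Put $r=\lfloor qL/(4D)\rfloor\ge K^{0.8}$. For a set $S$ of variables, let $\pi_S$ be the projection of $\Gamma^m$ onto the lanes that meet $S$.

\paragraph{Curves.}
Fix distinct $\alpha_1,\dots,\alpha_D\in\F_q$, and let $F'$ be the set of the other field elements. For each nonempty $S$ with $|S|\le D$, fix a polynomial map $\gamma^0_S:\F_q\to\F_q^2$ of degree less than $D$ whose values at the $\alpha_i$ include the grid points of all variables in $S$. An \emph{$S$-curve} is a map
\[
\gamma(\alpha)=\gamma_S^0(\alpha)+u\prod_{i=1}^D(\alpha-\alpha_i),\qquad u\in\F_q^2\setminus\{0\}.
\]
It has degree $D$, so it visits each point at most $D$ times. Its positions are the pairs $(\gamma(\alpha),z)$ with $(\alpha,z)\in F'\times[L]$.

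\paragraph{Windows and sets.}
A window is specified by a nonempty $S$ with $|S|\le D$, together with an $S'$-curve for each nonempty $S'\subseteq S$. There are $\poly(N)$ windows. The set $Q_i$ consists of all elements of $\Omega$ whose position is on one of these curves. Thus $|Q_i|\le2^DqL|\Gamma|^m\le K$.

Call $B\subseteq Q_i$ \emph{simple} if membership of an element depends only on its position and on the image of its label under $\pi_S$. There are at most $2^{|\Gamma|^D2^DqL}=2^{O(r)}$ simple sets. Let $\B_i$ consist of the simple sets $B$ such that
\begin{equation}\label{eq:B}
|V(a)\cap B|\ge r\quad\text{for every assignment $a$ that satisfies the clauses inside $S$}.
\end{equation}
This gives the bound $\sum_i|\B_i|\le2^{Cr}$. It also gives (a), with $V=V(a)$ for any satisfying assignment $a$.

Condition \eqref{eq:B} involves $a$ only through $a|_S$ and the values $p^a_e(v)$, for lanes $e$ meeting $S$ and points $v$ on the curves. These data form an $\F_2$-linear image of $a$ of dimension $O(qL)=o(N)$. Enumerating that image decides \eqref{eq:B}, so the construction takes time $2^{o(N)}$.

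\subsection{Proof of (b)}

Let $\varphi$ be unsatisfiable and $|U|\le GK$. Write $U_{v,z}$ for the set of labels that $U$ contains at position $(v,z)$, and let $n'=|F'|L$.

On a random $S$-curve, the point $\gamma(\alpha)$ for $\alpha\in F'$ takes each value with probability at most $1/(q^2-1)$. So for each nonempty $S$ with $|S|\le D$ we can choose an $S$-curve $\gamma_S$ with
\begin{equation}\label{eq:light}
\sum_{(\alpha,z)\in F'\times[L]}|U_{\gamma_S(\alpha),z}|\le\frac{q\,GK}{q^2-1}\le3Gn'.
\end{equation}
Say that $a$ \emph{fits} $S$ if, for at least half of the pairs $(\alpha,z)$, the image under $\pi_S$ of its label at $(\gamma_S(\alpha),z)$ lies in $\pi_S(U_{\gamma_S(\alpha),z})$. Define
\[
\mathrm{List}(S)=\{a|_S:\ a\text{ fits }S\}.
\]

We claim that $|\mathrm{List}(S)|<8G$. Suppose that $a$ and $a'$ differ on $S$. Then $p_e^a\circ\gamma_S$ and $p_e^{a'}\circ\gamma_S$ differ at some $\alpha_i$, for some lane $e$ meeting $S$. Their degree is less than $2tD\le\xi q/4$, so they agree on at most $\xi|F'|/2$ values of $\alpha$. By the choice of $\mathrm{Enc}$, the projected labels of $a$ and $a'$ agree on at most $\xi n'$ pairs $(\alpha,z)$.

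Now suppose that $8G$ assignments with distinct restrictions fit $S$. Each accounts for at least $n'/2$ triples $(\alpha,z,y)$ with $y\in\pi_S(U_{\gamma_S(\alpha),z})$, and any two share at most $\xi n'$ triples. The total number of such triples is then at least
\[
4Gn'-32G^2\xi n'=(4G-\tfrac12)n'>3Gn'.
\]
This contradicts \eqref{eq:light} and proves the claim.

Let $\mathcal A(S)$ consist of the assignments to $S$ that satisfy the clauses inside $S$ and whose restriction to each nonempty $S'\subseteq S$ lies in $\mathrm{List}(S')$. These sets have size at most $8G$ and are closed under restriction. By Lemma~\ref{lem:baby}, some $\mathcal A(S)$ with $|S|\le D$ is empty, and this $S$ is nonempty.

Consider the window $Q_i$ given by $S$ and the curves $\gamma_{S'}$. Let $B$ consist of the elements $((v,z),y)\in Q_i$ with $\pi_S(y)\notin\pi_S(U_{v,z})$. This set is simple and disjoint from $U$. It remains to check \eqref{eq:B}.

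Let $a$ satisfy the clauses inside $S$. Since $a|_S\notin\mathcal A(S)$, there is a nonempty $S'\subseteq S$ that $a$ does not fit. So for more than $n'/2$ pairs $(\alpha,z)$, the label of $a$ at $(\gamma_{S'}(\alpha),z)$ differs from every label of $U$ there, even after applying $\pi_{S'}$. It then also differs after applying $\pi_S$, which retains more lanes. Each position arises from at most $D$ pairs, so $|V(a)\cap B|\ge n'/(2D)\ge r$. Hence $B\in\B_i$. \qed

\end{document}
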